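\documentclass{amsart}

\usepackage{amsmath,amssymb,amsfonts}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{cit}[theorem]{Citation}
\newtheorem*{mainthm}{Theorems~\ref{thrm:obstruction} and~\ref{thrm:examples}}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Fp}{\mathbb{F}_p}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cN}{\mathcal{N}}

\DeclareMathOperator{\F}{F}
\DeclareMathOperator{\FP}{FP}
\DeclareMathOperator{\St}{St}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\SL}{SL}

\numberwithin{equation}{section}

\begin{document}

\title{Finiteness properties of contracting self-similar groups}
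\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We settle the question of whether a finitely presented contracting self-similar group has to be virtually nilpotent. The answer depends on the dimension $d$ of the limit space: it is yes for $d\le 1$ and no for every $d\ge 2$. More precisely, a contracting group of type $\FP_{d+1}$ is virtually nilpotent, while for each $d\ge1$ there is one of type $\F_d$ that is not. For the first statement we cover the limit $G$-space by sets of $d+1$ types and use the fact that the nerve has no $(d+1)$-simplices. For the second we use the Cartier operator to build contracting actions of certain metabelian groups. These are iterated monodromy groups of expanding self-coverings of Peano continua.
\end{abstract}

\maketitle
\thispagestyle{empty}

\section*{Introduction}

Contracting self-similar groups are the algebraic counterpart of expanding dynamical systems \cite{nekrashevych05}. They include the Grigorchuk group and the iterated monodromy groups of post-critically finite rational maps. Those coming from expanding maps of closed manifolds are virtually nilpotent \cite{gromov81}, and so are finitely presented. A standing question, going back to Nekrashevych and often stated as a conjecture, asks whether every finitely presented contracting group is virtually nilpotent.

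The evidence has pointed to a positive answer. The Grigorchuk group is not finitely presented \cite{grigorchuk84}, and Bartholdi extended this to a large class of contracting regular branch groups \cite{bartholdi03}. Contracting groups have no non-abelian free subgroups \cite{nekrashevych10}, whereas for many of them every finitely presented cover does have such subgroups, by work of Benli, Grigorchuk and de la Harpe \cite{benli13}. Here we show that the answer is negative, and we identify the finiteness property that does force virtual nilpotence. It is determined by the topological dimension of the limit space $\cJ_G$, which is defined in Section~\ref{sec:limit} and is always finite dimensional.

\begin{mainthm}
A contracting group $G$ with $\dim\cJ_G=d$ that is of type $\FP_{d+1}$ is virtually nilpotent. For every $d\ge 1$ there is a self-replicating contracting group $G$ with $\dim\cJ_G=d$ that is of type $\F_d$ and is not virtually nilpotent.
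\end{mainthm}

The first statement is proved by adapting an idea from Zaremsky's computation of the BNSR-invariants of the Houghton groups \cite{zaremsky20}. He covers a complex by ``blankets'' that come in a limited number of types, with distinct blankets of the same type disjoint. This bounds the dimension of the nerve, so a cycle built from commuting group elements cannot be filled there. Our blankets are open subsets of the limit $G$-space, and there are $d+1$ types. Contraction takes over the job of producing a map to the nerve: if $G$ is of type $\FP_{d+1}$, then a free resolution can be shrunk until it maps there. This limits the number of commuting subgroups that $G$ can have, and a counting argument then gives polynomial growth.

The groups in the second statement are not new. They are the higher rank lamplighter groups, the first finitely presented one being a torsion version of Baumslag's group \cite{baumslag72}. Other self-similar actions of them appear in \cite{bartholdi08,kochloukova20}. What is new, to our knowledge, is that they have faithful contracting actions. We obtain these from the Cartier operator, which divides pole orders by the characteristic. The same mechanism underlies Christol's theorem \cite{christol79}, and related virtual endomorphisms of $(\Z/p)\wr\Z^d$ were studied by Dantas and Sidki \cite{dantas18}.

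Section~\ref{sec:background} contains the definitions and the results we quote. Section~\ref{sec:groups} introduces the examples, states the two theorems and draws some consequences. Blankets and their nerve are the subject of Section~\ref{sec:cpx}, and the theorems are proved in Section~\ref{sec:proofs}.

\section{Background}\label{sec:background}

Our reference for self-similar groups is \cite{nekrashevych05}, and for group homology it is \cite{brown82}.

\subsection{Contracting groups}\label{sec:contracting}

Let $X$ be a finite set with at least two elements, and let $X^*$ be the rooted tree of words in $X$. For $g\in\Aut(X^*)$ and $v\in X^*$, the \emph{section} $g|_v\in\Aut(X^*)$ is defined by $g(vw)=g(v)\,g|_v(w)$. Sections satisfy
\begin{equation}\label{eq:cocycle}
(gg')|_v=g|_{g'(v)}\,g'|_v\text{.}
\end{equation}
A subgroup $G\le\Aut(X^*)$ is \emph{self-similar} if it contains all sections of its elements. In particular our self-similar groups act faithfully. Write $\St(k)$ for the finite index subgroup of $G$ fixing $X^k$ pointwise. The map $g\mapsto(g|_v)_{v\in X^k}$ is an injective homomorphism $\St(k)\to G^{X^k}$. By \eqref{eq:cocycle}, there are commuting left and right actions of $G$ on $X^k\times G$ given by
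\[
g\cdot(v,s):=(g(v),g|_v\,s)\quad\text{and}\quad (v,s)\cdot g:=(v,sg)\text{.}
\]

\begin{definition}[Contracting]
A self-similar group $G$ is \emph{contracting} if there is a finite set $\cN\subseteq G$ such that for each $g\in G$ we have $g|_v\in\cN$ for all long enough $v$. The smallest such $\cN$ is the \emph{nucleus}.
\end{definition}

We call $G$ \emph{self-replicating} if it is transitive on $X$ and, for some $x\in X$, the map $g\mapsto g|_x$ takes the stabilizer of $x$ onto $G$. We call $G$ \emph{regular} if for each $g\in G$ there is a $k$ such that every $v\in X^k$ satisfies $g(v)\ne v$ or $g|_v=1$. An element $g$ is \emph{finitary} if $g|_v=1$ for all long enough $v$.

Self-similar actions are built as follows. Take a finite index subgroup $G_0$ of a group $G$, a homomorphism $\phi\colon G_0\to G$, and a set $X\ni 1$ of representatives for the left cosets of $G_0$. For $g\in G$ and $x\in X$, let $g(x)\in X$ represent $gxG_0$, and put
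\begin{equation}\label{eq:recursion}
g|_x:=\phi\bigl(g(x)^{-1}gx\bigr)\text{.}
\end{equation}
The rule $g(xw)=g(x)\,g|_x(w)$ defines an action of $G$ on $X^*$. Taking $x=1$ shows that the kernel $K$ of this action satisfies $K\le G_0$ and $\phi(K)\le K$. If $K$ is trivial then $G$ is a self-similar group, and if in addition $\phi$ is surjective then $G$ is self-replicating.

\subsection{Limit spaces}\label{sec:limit}

Let $G$ be contracting, and let $X^{-\omega}$ be the Cantor set of left-infinite sequences $\dots x_2x_1$. Declare $(\dots x_2x_1,g)$ and $(\dots y_2y_1,g')$ in $X^{-\omega}\times G$ to be equivalent if there is a sequence $g_1,g_2,\dots$ in $G$, taking only finitely many values, such that for all $k$
\begin{equation}\label{eq:equiv}
g_k(x_k\dots x_1)=y_k\dots y_1\quad\text{and}\quad g_k|_{x_k\dots x_1}\,g=g'\text{.}
\end{equation}
The quotient space is the \emph{limit $G$-space} $\cX_G$, on which $G$ acts from the right. The \emph{limit space} is $\cJ_G:=\cX_G/G$. It is also the quotient of $X^{-\omega}$ by the relation defined using only the first equation in \eqref{eq:equiv}.

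For $(v,g)\in X^k\times G$, the \emph{tile} $T(v,g)$ is the image in $\cX_G$ of the set of pairs $(\xi,g)$ such that $\xi$ ends in $v$. Note that $T(z\cdot g)=T(z)g$.

\begin{cit}\cite[Chapter~3]{nekrashevych05}\label{cit:limit}
For a contracting group $G$, the space $\cX_G$ is locally compact and metrizable, and the action of $G$ on it is proper. The space $\cJ_G$ is compact and metrizable, with $\dim\cJ_G\le|\cN|-1$.
\end{cit}

The next result is needed only for Corollary~\ref{cor:img}. A \emph{Peano continuum} is a compact, connected, locally connected metric space.

\begin{cit}\cite[Chapters~3 and~5]{nekrashevych05}, \cite{nekrashevych18}\label{cit:img}
The iterated monodromy group of a locally expanding self-covering of a Peano continuum is contracting, and its limit space is homeomorphic to that continuum. Conversely, if $G$ is finitely generated, contracting, self-replicating and regular, then $\cJ_G$ is a Peano continuum, and the shift induces a self-covering of $\cJ_G$ that is locally expanding in a suitable metric and has iterated monodromy group $G$.
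\end{cit}

\subsection{Finiteness properties and dimension}

A group is of \emph{type $\F_m$} if it has a classifying space with finite $m$-skeleton. It is of \emph{type $\FP_m$} if the trivial module $\Z$ has a free resolution that is finitely generated in degrees at most $m$. Type $\F_m$ implies type $\FP_m$, type $\FP_1$ means finitely generated, and type $\F_2$ means finitely presented. Finitely generated virtually nilpotent groups have all of these properties.

We use the following classical facts about topological dimension. The first is due to Ostrand and the second to Hurewicz.

\begin{cit}\cite{engelking78}\label{cit:dim}
Let $J$ be a compact metrizable space.
\begin{enumerate}
\item If $\dim J\le d$, then every open cover of $J$ has a finite open refinement that splits into $d+1$ families, each consisting of pairwise disjoint sets.
\item If $J\to J'$ is a continuous map to a compact metrizable space and all fibers have dimension at most $0$, then $\dim J\le\dim J'$.
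\item A finite union of closed $0$-dimensional subspaces of $J$ is $0$-dimensional. A union of two arbitrary $0$-dimensional subspaces has dimension at most $1$.
\end{enumerate}
\end{cit}

\section{Higher rank lamplighter groups and statement of results}\label{sec:groups}

Fix $d\ge1$, a prime $p\ge d$ and distinct $\alpha_1,\dots,\alpha_d\in\Fp$. Set
\[
u_i:=t-\alpha_i\quad\text{and}\quad A:=\Fp[t,u_1^{-1},\dots,u_d^{-1}]\text{,}
\]
and for $n\in\Z^d$ write $u^n:=u_1^{n_1}\cdots u_d^{n_d}$. The ring $A$ is a principal ideal domain, and it is additively generated by the $u^n$. Define $\Gamma_d(p):=A\rtimes\Z^d$, with multiplication
\[
(a,n)(a',n')=(a+u^na',\,n+n')\text{.}
\]
For example $\Gamma_1(p)$ is the lamplighter group $(\Z/p)\wr\Z$. Each $\Gamma_d(p)$ is finitely generated and has the infinite torsion subgroup $A$, so it is not virtually nilpotent.

\begin{cit}\cite{bux04,bartholdi08}\label{cit:Fd}
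The group $\Gamma_d(p)$ is of type $\F_d$.
\end{cit}

To match this with \cite[Theorem~A]{bux04}, note that $A$ is the ring of $S$-integers of $\Fp(t)$ for a set $S$ of $d+1$ places. The upper triangular subgroup of $\SL_2(A)$ is therefore of type $\F_d$, and its quotient by $\{\pm1\}$ is commensurable with $\Gamma_d(p)$.

\subsection{Statement of results}

\begin{theorem}\label{thrm:obstruction}
Let $G$ be a contracting group and let $d=\dim\cJ_G$. If $G$ is of type $\FP_{d+1}$, then $G$ is virtually nilpotent.
\end{theorem}

Here $G$ need not be self-replicating, or transitive on any level of the tree. The second theorem shows that $d+1$ cannot be lowered to $d$.

\begin{theorem}\label{thrm:examples}
The group $\Gamma_d(p)$ has a faithful self-similar action, over an alphabet of $p^{3d}$ letters, that is contracting, self-replicating and regular. Its limit space has dimension $d$.
\end{theorem}

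\subsection{Consequences}

We start with the answer to the question in the introduction.

\begin{corollary}\label{cor:answer}
A contracting group with limit space of dimension at most $1$ is virtually nilpotent as soon as it is finitely presented. For each $d\ge2$ there is a finitely presented, self-replicating contracting group with $d$-dimensional limit space that is not virtually nilpotent.
\end{corollary}

\begin{proof}
Combine the two theorems with Citation~\ref{cit:Fd}.
\end{proof}

\begin{corollary}
A contracting group of type $\FP_\infty$, or just of type $\FP_{|\cN|}$, is virtually nilpotent.
\end{corollary}

\begin{proof}
By Citation~\ref{cit:limit} we have $\dim\cJ_G+1\le|\cN|$, so Theorem~\ref{thrm:obstruction} applies.
\end{proof}

In dynamical terms the results read as follows.

\begin{corollary}\label{cor:img}
If the iterated monodromy group of a locally expanding self-covering of a $d$-dimensional Peano continuum is of type $\FP_{d+1}$, then it is virtually nilpotent. For every $d\ge1$ this becomes false if $\FP_{d+1}$ is replaced by $\F_d$.
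\end{corollary}

\begin{proof}
Translate the two theorems using Citation~\ref{cit:img}, and apply Citation~\ref{cit:Fd}.
\end{proof}

The one-dimensional case covers a much studied class of groups. An automorphism $g$ has \emph{polynomial activity} if the number of $v\in X^k$ with $g|_v\ne1$ is bounded by a polynomial in $k$. Groups generated by bounded automata consist of such elements, and they are contracting \cite{bondarenko03}.

\begin{corollary}
A finitely generated contracting group whose elements have polynomial activity is finitely presented if and only if it is virtually nilpotent.
\end{corollary}

\begin{proof}
By Corollary~\ref{cor:answer} we only need $\dim\cJ_G\le1$. Consider the finite directed graph on $\cN\setminus\{1\}$ that has an edge labeled $x$ from $s$ to $s'$ whenever $s|_x=s'$. No vertex lies on two different simple cycles, since such a vertex would have exponential activity. Thus every left-infinite path is eventually periodic.

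Suppose $\dots x_2x_1$ and $\dots y_2y_1$ are distinct and have the same image in $\cJ_G$. A diagonal argument applied to the sections of the $g_k$ in \eqref{eq:equiv} gives $s_j\in\cN$ with $s_j(x_j)=y_j$ and $s_j|_{x_j}=s_{j-1}$. Some $s_j$ is non-trivial, and hence so are all later ones. It follows that $\dots x_2x_1$ is eventually periodic. The closed map $X^{-\omega}\to\cJ_G$ is therefore a homeomorphism over the complement of a countable set, and Citation~\ref{cit:dim}(3) gives $\dim\cJ_G\le1$.
\end{proof}

\section{Complexes}\label{sec:cpx}

Throughout this section $G$ is contracting and $d=\dim\cJ_G$. We construct a $d$-dimensional complex on which $G$ acts, and then maps from $G$ to its vertex set.

\subsection{Blankets}

Let $\pi\colon\cX_G\to\cJ_G$ be the quotient map, which is open. By Citation~\ref{cit:limit}, each $\zeta\in\cX_G$ has a finite stabilizer $G_\zeta$ and a $G_\zeta$-invariant open neighborhood $U_\zeta$ with $U_\zeta g\cap U_\zeta=\emptyset$ for $g\notin G_\zeta$. Use Citation~\ref{cit:dim}(1) to refine the cover of $\cJ_G$ by the $\pi(U_\zeta)$ to a cover by non-empty open sets $W_1,\dots,W_r$. Each $W_i$ has a \emph{type} in $\{0,\dots,d\}$, and different $W_i$ of the same type are disjoint. Choose $\zeta_i$ with $W_i\subseteq\pi(U_{\zeta_i})$, and put
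\[
\widetilde W_i:=\pi^{-1}(W_i)\cap U_{\zeta_i}\text{.}
\]
We borrow the following term from \cite{zaremsky20}.

\begin{definition}[Blanket]
The \emph{blankets} are the sets $\widetilde W_i\,g$, indexed by $1\le i\le r$ and the cosets $G_{\zeta_i}g$. The \emph{type} of $\widetilde W_i\,g$ is that of $W_i$.
\end{definition}

For fixed $i$, the blankets $\widetilde W_i\,g$ partition $\pi^{-1}(W_i)$. Hence the blankets form an open cover of $\cX_G$. Let $L$ be its nerve, and let $G$ act on $L$ from the left, with $g$ sending a blanket $Y$ to $g*Y:=Yg^{-1}$.

\begin{lemma}\label{lem:nerve}
The nerve $L$ has dimension at most $d$. Simplex stabilizers fix their simplices pointwise, and their orders all divide one positive integer.
\end{lemma}

\begin{proof}
Two blankets of the same type are disjoint, so the vertices of a simplex have different types. This gives the dimension bound. Since $G$ preserves types, a simplex stabilizer fixes each vertex of the simplex, and so it is conjugate into some $G_{\zeta_i}$. Its order thus divides $|G_{\zeta_1}|\cdots|G_{\zeta_r}|$.
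\end{proof}

\subsection{Maps to the nerve}

Contraction makes a cluster of tiles of a deep level small enough to fit under one blanket.

\begin{lemma}\label{lem:small}
Let $E\subseteq G$ be finite with $1\in E$. There is a $k$ such that for every $v\in X^k$, some blanket contains all the tiles $T(e\cdot(v,1))$ with $e\in E$.
\end{lemma}

\begin{proof}
Suppose that for every $k$ some $v_k\in X^k$ fails this. Pass to a subsequence along which, for each $e\in E$, the section $e|_{v_k}$ is a constant $s_e\in\cN$ and the words $e(v_k)$ converge to some $\xi_e\in X^{-\omega}$. Convergence means that for each $j$, the last $j$ letters of $e(v_k)$ eventually agree with those of $\xi_e$.

We claim $(\xi_e,s_e)$ is equivalent to $(\xi_1,1)$. Given $j$, take $k$ large in the subsequence and write $v_k=ww'$ with $w'\in X^j$. Put $g_j:=e|_w$, which lies in $\cN$ since $w$ is long. The words $w'$ and $g_j(w')$ consist of the last $j$ letters of $\xi_1$ and $\xi_e$ respectively, and $g_j|_{w'}=s_e$. So \eqref{eq:equiv} holds, which proves the claim.

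Choose a blanket containing the common image of the $(\xi_e,s_e)$. Its preimage in $X^{-\omega}\times G$ is an open set containing each $(\xi_e,s_e)$. For large $k$ in the subsequence, the blanket therefore contains $T(e(v_k),s_e)=T(e\cdot(v_k,1))$ for all $e\in E$. This contradicts the choice of $v_k$.
\end{proof}

\begin{corollary}\label{cor:maps}
Let $E\subseteq G$ be finite with $1\in E$. There are a $k$ and maps $f_v\colon G\to L^{(0)}$, for $v\in X^k$, such that for all $g\in G$:
\begin{enumerate}
\item $f_v(gE)$ spans a simplex of $L$, and
\item $f_v(\gamma g)=\gamma|_v*f_v(g)$ for all $\gamma\in\St(k)$.
\end{enumerate}
\end{corollary}

\begin{proof}
Take $k$ as in Lemma~\ref{lem:small}, and let $\beta(v,1)$ be a blanket that the lemma provides for $v$. Set $\beta(v,g):=\beta(v,1)g$. Then for all $z\in X^k\times G$ we have $\beta(z\cdot g)=\beta(z)g$, and $\beta(z)\supseteq T(e\cdot z)$ for $e\in E$. Define
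\[
f_v(g):=\beta\bigl(g^{-1}\cdot(v,1)\bigr)\text{.}
\]
Put $z=g^{-1}\cdot(v,1)$. For each $e\in E$ the blanket $f_v(ge)=\beta(e^{-1}\cdot z)$ contains the non-empty set $T(z)$, which proves (1). For $\gamma\in\St(k)$ we have $\gamma^{-1}\cdot(v,1)=(v,1)\cdot(\gamma|_v)^{-1}$. Since the two actions commute, $f_v(\gamma g)=f_v(g)(\gamma|_v)^{-1}$, which is (2).
\end{proof}

\section{The proofs}\label{sec:proofs}

\subsection{The obstruction}

We first use the nerve to bound the finite subgroups and the free abelian subgroups of $G$. The use of Tate cohomology to bound torsion follows Kropholler \cite{kropholler93}.

\begin{proposition}\label{prop:bounds}
Let $G$ be a contracting group of type $\FP_{d+1}$, where $d=\dim\cJ_G$. Then the orders of the finite subgroups of $G$ are bounded, and so are the ranks of its free abelian subgroups.
\end{proposition}

\begin{proof}
Let $F_*\to\Z$ be a free $\Z G$-resolution that is finitely generated in degrees at most $d+1$. Let $B_*\to\Z$ be the standard resolution, so $B_i$ has $\Z$-basis $G^{i+1}$. Choose an augmentation-preserving $G$-chain map $F_*\to B_*$. By finite generation there is a finite set $E\ni1$ such that, in degrees at most $d+1$, the image lies in the subcomplex $B^E_*$ spanned by the tuples whose entries lie in a single translate $gE$.

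Take $k$ and the $f_v$ from Corollary~\ref{cor:maps}, and put $H:=\St(k)$. By part (1) of that corollary, $f_v$ induces a chain map from $B^E_*$ to the simplicial chain complex $C_*(L)$. Composing gives an augmentation-preserving chain map $\theta_v\colon F_*\to C_*(L)$, so far defined in degrees at most $d+1$. By Lemma~\ref{lem:nerve} we have $C_{d+1}(L)=0$, so $\theta_v$ vanishes in degree $d+1$. It therefore extends by zero to a chain map on all of $F_*$. By part (2) of the corollary, $\theta_v(\gamma c)=\gamma|_v*\theta_v(c)$ for $\gamma\in H$.

Let $Z$ be the product cell complex $L^{X^k}$, which has dimension at most $D:=d|X|^k$. The group $H$ acts on $Z$ through the embedding $H\to G^{X^k}$. By Lemma~\ref{lem:nerve}, cell stabilizers fix their cells pointwise and have orders dividing some integer $M\ge1$. The tensor power $F_*^{\otimes X^k}$ with the diagonal action is a resolution of $\Z$, so it receives an augmentation-preserving $H$-chain map from $F_*$. Following this by $\bigotimes_v\theta_v$ gives an augmentation-preserving $H$-chain map
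\[
F_*\to C_*(Z)\text{.}
\]

Now let $\Lambda\le H$ and let $V$ be a $\Z\Lambda$-module. The composite
\[
F_*\otimes V\to C_*(Z)\otimes V\to V
\]
is a quasi-isomorphism, so $H_*(\Lambda;V)$ is a retract of the equivariant homology $H_*^\Lambda(Z;V)$. The latter is the limit of a spectral sequence with
\[
E^1_{ij}=\bigoplus_\sigma H_j(\Lambda_\sigma;V)\text{,}
\]
where $\sigma$ runs over representatives for the $\Lambda$-orbits of $i$-cells \cite[Section~VII.7]{brown82}. A non-zero term of total degree $D+1$ has $0\le i\le D$, hence $j>0$, and so it is annihilated by $M$. We conclude that
\begin{equation}\label{eq:exponent}
M^{D+1}\cdot H_{D+1}(\Lambda;V)=0\quad\text{for all }\Lambda\le H\text{ and all }V\text{.}
\end{equation}

Since $H_{D+1}(\Z^{D+1};\Z)=\Z$, the group $H$ does not contain $\Z^{D+1}$. If $\Lambda\le H$ is finite, then dimension shifting in Tate cohomology \cite[Section~VI.5]{brown82} gives a module $V$ with
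\[
H_{D+1}(\Lambda;V)=\widehat H^{-D-2}(\Lambda;V)\cong\widehat H^0(\Lambda;\Z)=\Z/|\Lambda|\text{.}
\]
By \eqref{eq:exponent}, $|\Lambda|$ divides $M^{D+1}$. This proves both claims for $H$, and they pass to $G$ because $H$ has finite index.
\end{proof}

The second step does not involve the limit space.

\begin{proposition}\label{prop:growth}
Let $G$ be a finitely generated contracting group. Suppose its finite subgroups have order at most $b$ and its free abelian subgroups have rank at most $D$. Then $G$ is virtually nilpotent.
\end{proposition}

\begin{proof}
A direct product of non-trivial groups inside $G$ has at most $c:=D+\log_2b$ factors. Indeed, pick a non-trivial cyclic subgroup of each factor. At most $D$ of these are infinite and at most $\log_2b$ are finite.

Fix a level $k$. Choose $Y\subseteq X^k$ minimal subject to the homomorphism
\[
\St(k)\to G^Y,\qquad g\mapsto(g|_v)_{v\in Y}
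\]
being injective. This is possible because it is injective for $Y=X^k$. By minimality, the image meets each factor of $G^Y$ non-trivially. So $\St(k)$ contains a direct product of $|Y|$ non-trivial groups, and $|Y|\le c$.

Let $P$ be the subgroup of $G$ fixing each of the points $(v,1)$, $v\in Y$, under the left action on $X^k\times G$. Then $P\cap\St(k)$ is trivial, so $P$ is finite and $|P|\le b$. The non-empty fibers of the map
\begin{equation}\label{eq:code}
G\to(X^k\times G)^Y,\qquad g\mapsto\bigl(g(v),g|_v\bigr)_{v\in Y}
\end{equation}
are the left cosets of $P$, so they have at most $b$ elements.

Let $S$ be a finite symmetric generating set containing $\cN$ and $1$. Choose $m$ such that $g|_v\in S$ for all $g\in S^2$ and $v\in X^m$. By \eqref{eq:cocycle}, the sections at level $m$ of an element of $S^{2\ell}$ lie in $S^\ell$. By induction, the sections at level $jm$ of an element of $S^{2^j}$ lie in $S$. Applying \eqref{eq:code} with $k=jm$ gives
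\[
|S^{2^j}|\le b\,\bigl(|X|^{jm}|S|\bigr)^c\text{.}
\]
The constants $b$, $c$ and $m$ do not depend on $j$, so $G$ has polynomial growth. It is virtually nilpotent by Gromov's theorem \cite{gromov81}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thrm:obstruction}]
A group of type $\FP_{d+1}$ is finitely generated. Proposition~\ref{prop:bounds} supplies the remaining hypotheses of Proposition~\ref{prop:growth}.
\end{proof}

\subsection{The examples}

We return to the notation of Section~\ref{sec:groups} and write $\Gamma=\Gamma_d(p)$. For $a\in A$, let $\nu_i(a)$ be the order of vanishing at $\alpha_i$, and let $\deg a$ be the degree of the numerator minus that of the denominator. As usual $\nu_i(0)=\infty$ and $\deg0=-\infty$.

Every $a\in A$ has a unique expression
\begin{equation}\label{eq:expansion}
a=a_0^p+a_1^p\,t+\dots+a_{p-1}^p\,t^{p-1}\quad\text{with }a_j\in A\text{.}
\end{equation}
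For existence, write $a$ as a polynomial divided by some $u^{pn}$. Uniqueness holds because the non-zero terms have different degrees modulo $p$. The \emph{Cartier operator} $\kappa\colon A\to A$ is given by $\kappa(a):=a_{p-1}$. It is additive and surjective, and it satisfies
\begin{equation}\label{eq:cartier}
\kappa(b^pa)=b\,\kappa(a)\quad\text{and}\quad\kappa(t^{p-1-j}a)=a_j
\end{equation}
for $b\in A$ and $0\le j\le p-1$. We also have
\begin{equation}\label{eq:poles}
\deg\kappa(a)+1\le\frac{\deg a+1}{p}\quad\text{and}\quad\nu_i(\kappa(a))+1\ge\frac{\nu_i(a)+1}{p}\text{.}
\end{equation}
The first inequality holds because $\deg a$ is the largest degree of a term of \eqref{eq:expansion}. For the second, expand instead as $a=\sum_{j=0}^{p-1}b_j^pu_i^j$. Since $\kappa(u_i^j)$ is $0$ for $0\le j<p-1$ and is $1$ for $j=p-1$, we get $\kappa(a)=b_{p-1}$. The non-zero terms have different values of $\nu_i$ modulo $p$, so $\nu_i(a)\le p\,\nu_i(b_{p-1})+p-1$.

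We measure the poles of $a\in A$ by the non-negative integer
\[
\delta(a):=\max\{0,\ \deg a+1,\ -\nu_1(a)-2,\ \dots,\ -\nu_d(a)-2\}\text{.}
\]
Each sublevel set of $\delta$ is finite. We have $\delta(a\pm a')\le\max\{\delta(a),\delta(a')\}$ and $\delta(u^na)\le\delta(a)+\|n\|$, where $\|n\|:=\sum_i|n_i|$. The zero set of $\delta$ is the additive group
\[
R:=\{f/(u_1\cdots u_d)^2\mid f\in\Fp[t],\ \deg f<2d\}\text{.}
\]
Fix an irreducible $h\in\Fp[t]$ of degree $2d$. It is coprime to each $u_i$, so $R$ maps bijectively onto $A/hA$.

\begin{definition}[The action]
Let $\Gamma_0:=hA\rtimes p\Z^d\le\Gamma$, and define
\[
\phi\colon\Gamma_0\to\Gamma,\qquad\phi(ha,pn):=(\kappa(a),n)\text{.}
\]
By \eqref{eq:cartier} this is a surjective homomorphism. The set $X:=R\times\{0,\dots,p-1\}^d$ has $p^{3d}$ elements and represents the left cosets of $\Gamma_0$. We let $\Gamma$ act on $X^*$ as in \eqref{eq:recursion}.
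\end{definition}

Explicitly, let $g=(a,n)$ and $x=(c,\varepsilon)\in X$. Then $g(x)=(c',\varepsilon')\in X$ and $g|_x=(a',n')\in\Gamma$ are determined by
\begin{equation}\label{eq:sections}
\begin{gathered}
n+\varepsilon=\varepsilon'+pn',\qquad c'\equiv a+u^nc\pmod{hA},\\
a'=\kappa\bigl(u^{-\varepsilon'}(a+u^nc-c')/h\bigr)\text{.}
\end{gathered}
\end{equation}

\begin{lemma}\label{lem:faithful}
The action is faithful.
\end{lemma}

\begin{proof}
Let $K$ be the kernel, so $K\le\Gamma_0$ and $\phi(K)\le K$. The image of $K$ in $\Z^d$ is contained in $p$ times itself, and so is trivial. Thus $K$ is an additive subgroup of $hA$. Being normal, it is invariant under multiplication by each $u^n$, so it is an ideal $fA$ with $f\in hA$.

The condition $\phi(K)\le K$ says $\kappa((f/h)A)\subseteq fA$. By \eqref{eq:cartier}, all the coefficients $a_j$ in the expansion \eqref{eq:expansion} of $f/h$ lie in $fA$. Hence $f/h\in f^pA$. If $f\ne0$ this gives $1\in hf^{p-1}A$, which is impossible as $h$ is not a unit of $A$.
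\end{proof}

\begin{lemma}\label{lem:contracting}
The action is contracting, and every element of $A$ is finitary.
\end{lemma}

\begin{proof}
In the notation of \eqref{eq:sections}, put $b:=a+u^nc-c'$. Since $\delta(c)=\delta(c')=0$, we have $\delta(b)\le\max\{\delta(a),\|n\|\}$. Passing from $b$ to $u^{-\varepsilon'}b/h$ does not raise the degree, and lowers each $\nu_i$ by at most $p-1$. So \eqref{eq:poles} gives
\[
\deg a'+1\le\frac{\deg b+1}{p}\quad\text{and}\quad\nu_i(a')+2\ge\frac{\nu_i(b)+2}{p}\text{.}
\]
Together with $n_i'=\lfloor(n_i+\varepsilon_i)/p\rfloor$, this shows
\begin{equation}\label{eq:shrink}
\delta(a')\le\frac{\max\{\delta(a),\|n\|\}}{p}\quad\text{and}\quad|n_i'|\le\left\lceil\frac{|n_i|}{p}\right\rceil\text{.}
\end{equation}
Now iterate. By the second inequality, from some level on all sections of $g$ have $|n_i|\le1$ for each $i$. By the first, from some later level on they all lie in the finite set
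\[
\{(a,n)\mid\delta(a)\le d\text{ and }|n_i|\le1\text{ for all }i\}\text{.}
\]
Thus the action is contracting.

If $n=0$ then $n'=0$ and $\delta(a')\le\delta(a)/p$. So at some level, all sections of a given element of $A$ lie in $R$. If $n=0$ and $a\in R$, then $c'=a+c$ and $a'=0$. Hence all sections at the next level are trivial.
\end{proof}

On second coordinates, the action is addition in base $p$. For a word $w=x_k\dots x_1$ with $x_j=(c_j,\varepsilon^{(j)})$, put $\lambda(w):=\sum_{j=1}^kp^{k-j}\varepsilon^{(j)}\in\Z^d$. If $g=(a,n)$ and $g|_w=(a',n')$, then induction on $k$ using \eqref{eq:sections} gives
\begin{equation}\label{eq:adding}
n+\lambda(w)=\lambda(g(w))+p^kn'\text{.}
\end{equation}

\begin{lemma}\label{lem:dimension}
The limit space $\cJ_\Gamma$ has dimension at most $d$.
\end{lemma}

\begin{proof}
Call $(\varepsilon^{(j)})_{j\ge1}$ the \emph{digit sequence} of $\xi=\dots x_2x_1$, and define
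\[
\rho(\xi):=\sum_{j\ge1}p^{-j}\varepsilon^{(j)}\in\R^d/\Z^d\text{.}
\]
Suppose $\xi$ and $\eta=\dots y_2y_1$ have the same image in $\cJ_\Gamma$, as witnessed by a sequence $(g_k)$ with finitely many values. Apply \eqref{eq:adding} to $g_k$ and $x_k\dots x_1$, divide by $p^k$ and let $k\to\infty$. This gives $\rho(\xi)=\rho(\eta)$, so $\rho$ induces a continuous map $\cJ_\Gamma\to\R^d/\Z^d$.

Suppose in addition that $\xi$ and $\eta$ have the same digit sequence. Then by \eqref{eq:adding} the image of $g_k$ in $\Z^d$ is divisible by $p^k$, so $g_k\in A$ for all large $k$. By Lemma~\ref{lem:contracting} there is an $r$ such that each of these finitely many elements changes only the first $r$ letters of any word. Thus $x_j=y_j$ for $j\le k-r$ and all large $k$, and $\xi=\eta$. In other words, the Cantor set of sequences with a given digit sequence embeds in $\cJ_\Gamma$.

A point of $\R^d/\Z^d$ comes from at most $2^d$ digit sequences. Each fiber of $\cJ_\Gamma\to\R^d/\Z^d$ is therefore a finite union of Cantor sets. The lemma follows from parts (3) and (2) of Citation~\ref{cit:dim}.
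\end{proof}

\begin{proof}[Proof of Theorem~\ref{thrm:examples}]
The action is faithful and contracting by Lemmas~\ref{lem:faithful} and~\ref{lem:contracting}, and it is self-replicating because $\phi$ is surjective. To see that it is regular, let $g=(a,n)$. If $n=0$ then $g$ is finitary. If $n\ne0$, then by \eqref{eq:adding} $g$ fixes no word of length $k$ once $n\notin p^k\Z^d$.

Lemma~\ref{lem:dimension} gives $\dim\cJ_\Gamma\le d$. The group $\Gamma$ is of type $\FP_d$ by Citation~\ref{cit:Fd} and is not virtually nilpotent, so Theorem~\ref{thrm:obstruction} rules out $\dim\cJ_\Gamma\le d-1$.
\end{proof}

\begin{remark}
Our examples have torsion, and we do not know whether a torsion-free, finitely presented contracting group must be virtually nilpotent. By Theorem~\ref{thrm:obstruction} and Proposition~\ref{prop:growth}, a counterexample would have a limit space of dimension at least $2$ and would contain free abelian groups of every finite rank.
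\end{remark}

\end{document}
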